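# A sharp Hopf–Stiefel bound for isotropy over function fields of quadrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ and $q$ be anisotropic quadratic forms over an arbitrary field $F$, possibly singular. Suppose that $q$ has isotropy index $i\ge1$ over the function field of $p$. We prove that $\dim q\ge i+(d\circ i)$, where $d$ is the Izhboldin dimension of $p$ and $\circ$ is the Hopf–Stiefel function. This proves in full Scully's conjectural generalization of Hoffmann's separation theorem. The bound is sharp in every characteristic, and it determines all possible values of $\dim p$, $\dim q$ and the isotropy indices of the two forms over $F(p)$. The proof uses secant lines and classical intersection theory.

## 1. Introduction

The *isotropy index* $\mathfrak i_0(\varphi)$ of a quadratic form $\varphi$ is the largest dimension of a subspace on which $\varphi$ vanishes. Throughout, $p$ and $q$ are anisotropic quadratic forms of dimension at least $2$ over a field $F$. We make no assumption on the characteristic or on nonsingularity. Write $F(p)$ for the function field of the projective quadric $p=0$, and put

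$$
r=\mathfrak i_0(p_{F(p)}),\qquad d=\dim p-r,\qquad i=\mathfrak i_0(q_{F(p)}),\qquad m=\dim q-i.
$$

The integer $d$ is the *Izhboldin dimension* of $p$. Let $k=\dim q-2i=m-i$, and define $s$ by $2^s<\dim p\le 2^{s+1}$.

**Conjecture** (Scully [S2], [S3, Conjecture 1.1]). *We have $\dim q=a2^{s+1}+\epsilon$ for some integers $a\ge0$ and $-k\le\epsilon\le k$.*

For $\dim q\le 2^s$, this is the separation theorem of Hoffmann [Ho] and Hoffmann–Laghribi [HL].

### Previous results

The conjecture is trivial for $k\ge 2^s-1$. The following results are due to Scully.

* In characteristic $\ne2$, it holds for $k<2^{s-1}$ and in several other cases [S2]. The best general range I know of for nonsingular forms is $k\le 2^{s-1}+2^{s-2}$, reported in [S4, §1].
* For quasilinear forms in characteristic $2$, the main theorem of [S3] proves it in six cases, including $k\le 2^{s-1}$.
* The whole quasilinear case was later proved in [S4], with an optimal refinement involving $d$.

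The conjecture and its refinement are expected to hold for all forms; see [S4, §1] and Scully–Zhu [SZ, §1], where the nonquasilinear case is left open.

Three related inequalities are known. Let $2^u$ be the largest power of $2$ dividing $d$.

**(a)** If $i\ge1$, then $m\ge d$ (Karpenko–Merkurjev [KM]; Totaro [To] for singular forms).

**(b)** We have $r\le 2^u$. This is Karpenko's theorem [K1], extended to characteristic $2$ in [S0, Pr, K2].

**(c)** If $i>2^u$, then $m\ge d+2^u$. This was proved by Scully for nonsingular and for quasilinear forms; see [S1] and [S4, §1].

### New results

For positive integers $a,b$, the *Hopf–Stiefel number* is

$$
a\circ b=\min\{n\ge 0:\ (X+Y)^n\in (X^a,Y^b)\subset\mathbb F_2[X,Y]\}.
$$

**Theorem A.** *Let $p,q$ be anisotropic quadratic forms of dimension at least $2$ over any field. If $i\ge1$, then*

$$
d\circ i\le m.
$$

*Equivalently, $\binom mj$ is even whenever $0\le j\le m$ and $k<j<d$.*

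Taking $q=p$ gives $d\circ r=d$. There are no other restrictions on these four integers.

**Theorem B.** *Let $F_0$ be any field. A quadruple $(d,r,m,i)$ of positive integers arises from a pair of anisotropic forms over some extension of $F_0$ if and only if*

$$
d\circ r=d\qquad\text{and}\qquad d\circ i\le m.
$$

**Corollary C.** *Scully's conjecture holds for all anisotropic forms over all fields.*

We also obtain, for all forms, the refinement for $d>2^s$ that [S4, Theorem 1.2] proves for quasilinear forms.

**Corollary D.** *Suppose that $i\ge1$ and $d>2^s$. Put $y_t=\lceil d/2^t\rceil-1$. Then $\dim q=a2^{s+2}+\epsilon$ for integers $a,\epsilon$ satisfying one of the following.*

1. *$a\ge1$ and $|\epsilon|\le k$.*
2. *$a\ge0$, $\epsilon>0$, and there are integers $0\le t\le s-1$ and $0<x<2^{s+1-t}-y_t$ such that*
$$
k\ge y_t2^t,\qquad (x+y_t)2^{t+1}-k\le\epsilon\le x2^{t+1}+k.
$$

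Theorem A implies (a), (b) and (c) for all forms, and its proof uses none of them. In particular, it gives a proof of Karpenko's theorem that is uniform in the characteristic and does not use Steenrod operations.

For quasilinear forms, [S4] also has results involving further information, such as whether $p$ is a quasi-Pfister neighbour when $d=2^s$. We do not address their analogues here.

### Method

Let $P$ and $Q$ be the two projective quadrics. A maximal totally isotropic subspace of $q_{F(p)}$ is a rational family of linear subspaces of $Q$, parametrized by $P$. We consider unordered pairs of points of $P$ whose subspaces meet, and count the pairs in which the two points coalesce.

Section 4 shows that such a count is even because $Q$ has no point of odd degree. Section 5 shows that it is congruent to $\binom mj$. To allow singular quadrics, Section 3 first extends the family to the ambient projective space of $P$.

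The construction is a variant of the classical double point class [Fu, §9.3]. Using the exchange of two points to obtain parity statements is an idea from Rost's degree formula; see Haution [Ha]. The auxiliary form $\tau$ in Section 3 has a quasilinear precursor in [S1, Theorem 6.6]. The examples for Theorem B adapt Pfister's argument on products of sums of squares [Pf].

## 2. Preliminaries

Projective spaces and projective bundles parametrize lines. The polar form of $\varphi$ is $b_\varphi(v,w)=\varphi(v+w)-\varphi(v)-\varphi(w)$. We use the following standard facts, valid for all quadratic forms.

* There is a Witt decomposition $\varphi\simeq a\mathbb H\perp b\langle0\rangle\perp\varphi_{\rm an}$, with $\varphi_{\rm an}$ anisotropic and $\mathfrak i_0(\varphi)=a+b$.
* Anisotropic forms stay anisotropic over purely transcendental extensions [EKM, Lemma 7.15]. Such extensions therefore preserve $\mathfrak i_0$.
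* Every closed point of an anisotropic projective quadric has even degree (Springer's theorem, [EKM, Corollary 18.5]). The same then holds for any scheme of finite type mapping to that quadric.

**Lemma 2.1.** *Let $\varphi$ be a quadratic form over a field $L$, and let $\lambda_1,\dots,\lambda_e$ be linear forms on its space. If $\varphi$ is anisotropic on $\bigcap_l\ker\lambda_l$, then $\varphi+\sum_l t_l\lambda_l^2$ is anisotropic over the rational function field $L(t_1,\dots,t_e)$.*

*Proof.* First let $e=1$. Suppose that $\varphi(v)+t\lambda(v)^2=0$ for a polynomial vector $v$ of degree $n$, with leading coefficient $v_n\ne0$. The coefficient of $t^{2n+1}$ gives $\lambda(v_n)=0$. The coefficient of $t^{2n}$ then gives $\varphi(v_n)=0$, a contradiction.

In general, $\varphi+\sum_{l<e}t_l\lambda_l^2$ is anisotropic on $\ker\lambda_e$ by induction, and the case $e=1$ applies. ∎

**Lemma 2.2.** *Let $C$ be a closed subvariety of the projective quadric $\varphi=0$. If $\dim C\ge\mathfrak i_0(\varphi)$, then $C$ has even degree in projective space.*

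*Proof.* Take a Witt decomposition as above and adjoin indeterminates $t_1,\dots,t_a$. The form then has a subspace $V'$ of codimension $\mathfrak i_0(\varphi)$ on which it restricts to $\langle t_1,\dots,t_a\rangle\perp\varphi_{\rm an}$. This restriction is anisotropic by Lemma 2.1.

Intersect $[C]$ with hyperplanes cutting out $\mathbb P(V')$, and then with $\dim C-\mathfrak i_0(\varphi)$ further hyperplane classes. The result is represented by a zero-cycle of degree $\deg C$ supported on $C\cap\mathbb P(V')$. Its degree is even by Springer's theorem. ∎

We use integral Chow groups as in [Fu]. Intersection with the pullback of a Cartier divisor $D$ is written $D\cdot(-)$. It takes values in the Chow group of the inverse image of $D$, whether or not the intersection is proper. These operations commute with each other, with Chern classes, with flat pullback and with proper pushforward [Fu, Chapters 2, 3 and 6].

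A section $\nu$ of a rank $e$ bundle $\mathcal M$ on a variety $T$ has a *localized top Chern class* $\mathbf Z(\nu)$, of dimension $\dim T-e$, in the Chow group of its zero scheme. Its image in $\mathrm{CH}(T)$ is $c_e(\mathcal M)\cap[T]$. Its formation commutes with flat pullback and with restriction to an effective Cartier divisor [Fu, Proposition 14.1].

From now on, $U$ and $V$ are the spaces of $p$ and $q$. Put

$$
\mathbb P=\mathbb P(U),\qquad N=\dim\mathbb P=d+r-1.
$$

Let $P\subset\mathbb P$ and $Q\subset\mathbb P(V)$ be the quadrics. Since $p$ is anisotropic, it is an irreducible polynomial, so $P$ is integral. Let $\eta$ be its generic point and $K=F(p)$.

For a scheme $T$ over $P$, restriction to the generic fibre is a map

$$
\mathrm{CH}_{e+N-1}(T)\to\mathrm{CH}_e(T_\eta),\qquad \gamma\mapsto\gamma_\eta.
$$

Degrees on generic fibres are taken over $K$.

## 3. Extending the isotropic subspace

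**Proposition 3.1.** *Assume $i\ge1$. After a purely transcendental extension of $F$, there exist an open neighbourhood $\Omega\subset\mathbb P$ of $\eta$, an equation $f$ of $P\cap\Omega$, a rank $i$ subbundle $\mathcal E\subset V\otimes\mathcal O_\Omega$, and a quadratic form $\tau$ on $\mathcal E$, such that*

$$
q|_{\mathcal E}=f\tau
$$

*and the fibre $\tau_\eta$ is anisotropic over $K$.*

Such an extension does not change $d,r,m,i$.

*Proof.* Choose coordinates, and put $f=p(1,x,x_2,\dots,x_N)$ and $\kappa=F(x_2,\dots,x_N)$. Since $p$ is anisotropic, $f$ is irreducible of degree exactly $2$ in $\kappa[x]$. The local ring of $\mathbb P$ at $\eta$ is $\mathcal O=\kappa[x]_{(f)}$. Its residue field $K$ has $\kappa$-basis $1,x$.

Let $V_0$ be the radical of $b_q$. It is zero unless the characteristic is $2$. We first show:

$$
v\in V_0\otimes\mathcal O,\quad q(v)\in f^2\mathcal O\quad\Longrightarrow\quad v\equiv0\pmod f. \tag{1}
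$$

Write $v=v'+xv''+fw$, with $v',v''\in V_0\otimes\kappa$ and $w\in V_0\otimes\mathcal O$. The form $q$ is additive on the radical, so

$$
q(v)=q(v')+x^2q(v'')+f^2q(w).
$$

Thus $f^2$, which has degree $4$, divides $q(v')+x^2q(v'')$ in $\kappa[x]$. Hence $q(v')=q(v'')=0$. Since $q_\kappa$ is anisotropic, $v'=v''=0$. This proves (1).

Let $E\subset V_K$ be totally isotropic of dimension $i$. Choose a basis of $E$ whose first $c$ vectors form a basis of $E\cap(V_0)_K$. Lift it to $v_1,\dots,v_i\in V\otimes\mathcal O$, with $v_1,\dots,v_c\in V_0\otimes\mathcal O$. Then

$$
q\Big(\sum_l u_lv_l\Big)=f\tau_0(u_1,\dots,u_i)
$$

for a quadratic form $\tau_0$ over $\mathcal O$. By (1), its reduction $\bar\tau_0$ is anisotropic on the subspace $u_{c+1}=\dots=u_i=0$.

The reductions of $v_{c+1},\dots,v_i$ are independent modulo the radical. We can therefore choose $w_{c+1},\dots,w_i\in V\otimes\mathcal O$ with $b_q(v_n,w_l)\equiv\delta_{nl}\pmod f$ for all $n$ and all $l>c$.

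Adjoin indeterminates $t_{c+1},\dots,t_i$ to $F$, and replace $v_l$ by $v_l+t_lfw_l$ for $l>c$. For the new vectors, $q(\sum u_lv_l)=f\tau(u)$, where

$$
\bar\tau(u)=\bar\tau_0(u)+\sum_{l>c}t_lu_l^2.
$$

This form is anisotropic by Lemma 2.1. The new vectors are independent modulo $f$, so they span the required subbundle on a neighbourhood of $\eta$. ∎

## 4. A parity theorem for secant lines

### Lines through the generic point

Let $G=\mathrm{Gr}(2,U)$ be the variety of lines in $\mathbb P$, and let $S$ be its tautological bundle. Put $\sigma=c_1(\det S^\vee)$. We use the same notation for bundles and classes as for their pullbacks. Let $\Lambda\subset G$ be the closed subset of lines contained in $P$.

Consider the incidence variety $I=\mathbb P(S)=\{(x,\ell):x\in\ell\}$. If $\xi\in U_K$ represents $\eta$, the fibre of $I\to\mathbb P$ over $\eta$ is

$$
\Pi=\mathbb P(U_K/K\xi)\cong\mathbb P_K^{N-1}.
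$$

On $\Pi$, the class $\sigma$ is the hyperplane class.

The subset of $\Pi$ lying over $\Lambda$ is the quadric of the form induced by $p$ on $\xi^\perp/K\xi$. This form has isotropy index at most $r-1$, because the inverse image of a totally isotropic subspace is totally isotropic for $p_K$. Lemma 2.2 and the projection formula give the following.

**Lemma 4.1.** *Let $C$ be a proper $K$-scheme with a $K$-morphism to $\Pi$. If $\gamma$ is a cycle on $C$ of dimension $e\ge r-1$ lying over $\Lambda$, then $\deg(\sigma^e\cap\gamma)$ is even.* ∎

### Unordered pairs

Let $H=\mathbb P(\mathrm{Sym}^2(S^\vee))$, with tautological line bundle $J\subset\mathrm{Sym}^2(S^\vee)$. This is a smooth projective variety of dimension $2N$. It parametrizes pairs $(\ell,\zeta)$, where $\zeta$ is an effective divisor of degree $2$ on the line $\ell$.

Put $Z=I\times_GI=\{(x,y,\ell)\}$, and define

$$
\pi:Z\to H,\qquad (x,y,\ell)\mapsto(\ell,x+y).
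$$

A binary quadratic form vanishing at $x$ is uniquely the product of a given equation of $x$ and another linear form. Hence $(\pi,x)$ identifies $Z$ with the universal divisor in $H\times_GI$. In particular, $\pi$ is finite and flat of degree $2$, in every characteristic.

The diagonal $\Delta\cong I$ is a Cartier divisor on $Z$. Let $L_1,L_2\subset S$ be the two tautological line bundles on $Z$. Then $\Delta$ is the zero scheme of $L_1\otimes L_2\to\det S$. Also,

$$
\pi^*J\cong(S/L_1)^\vee\otimes(S/L_2)^\vee\cong L_1\otimes L_2\otimes(\det S^\vee)^{\otimes2}.
$$

Consequently,

$$
c_1(\mathcal O_Z(\Delta))=\sigma-c_1(J). \tag{2}
$$

Let $H_P\subset H$ be the zero scheme of the section of $\mathrm{Sym}^2(S^\vee)/J$ induced by $p$. Its geometric points are the pairs with $\zeta\subset P$ as schemes. On $H_P$, the restriction $p|_S$ is a section of $J$, and it vanishes exactly over $\Lambda$.

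Put $Z_P=\pi^{-1}(H_P)$ and $\Delta_P=\Delta\cap Z_P$. Both are schemes over $P$ through the point $x$, and $(\Delta_P)_\eta$ is closed in $\Pi$. For $w\in\mathrm{CH}_{N+r-1}(H_P\times Q)$, define

$$
\rho(w)=\big(\sigma^{r-1}\cap(\Delta\cdot\pi^*w)\big)_\eta\ \in\ \mathrm{CH}_0\big((\Delta_P)_\eta\times_KQ_K\big).
$$

Here and below, $\pi$ also denotes its product with an identity map.

**Proposition 4.2.** *The degree of $\rho(w)$ is even for every $w\in\mathrm{CH}_{N+r-1}(H_P\times Q)$.*

*Proof.* We may assume that $w=[W]$ for an integral closed subscheme $W$. Put $\widetilde W=W\times_HZ$. Its generic fibre $\widetilde W_\eta$ is empty or of pure dimension $r$, and it maps to $\Pi$. By (2),

$$
\deg\rho(w)=\deg\big(\sigma^r\cap[\widetilde W_\eta]\big)-\deg\big(\sigma^{r-1}c_1(J)\cap[\widetilde W_\eta]\big).
$$

The section $p|_S$ shows that $c_1(J)\cap[\widetilde W_\eta]$ is represented by a cycle lying over $\Lambda$. By Lemma 4.1,

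$$
\deg\rho(w)\equiv\deg\big(\sigma^r\cap[\widetilde W_\eta]\big)\pmod2. \tag{3}
$$

If $W$ lies over $\Lambda$, a second application of Lemma 4.1 finishes the proof.

Otherwise, consider the $\mathbb P^1$-bundle $\Sigma=W\times_GI$ over $W$. It is an integral projective variety of dimension $N+r$. Let $g:\Sigma\to\mathbb P$ be the natural map. Since $W$ does not lie over $\Lambda$, the scheme $D=g^{-1}(P)$ is an effective Cartier divisor on $\Sigma$.

The divisor $D$ contains $\widetilde W$. The two are equal as schemes over $G\setminus\Lambda$, because there $p|_S$ generates $J$. Thus $[D_\eta]-[\widetilde W_\eta]$ lies over $\Lambda$. Lemma 4.1 and (3) give

$$
\deg\rho(w)\equiv\deg\big(\sigma^r\cap[D_\eta]\big)\pmod2. \tag{4}
$$

Write $g_*(\sigma^r\cap[\Sigma])=\lambda[\mathbb P]$. Intersecting with the divisor $P$ and using the projection formula, we get

$$
(g|_D)_*(\sigma^r\cap[D])=\lambda[P]\quad\text{in }\mathrm{CH}_{N-1}(P)=\mathbb Z\cdot[P].
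$$

So the degree on the right of (4) equals $\lambda$. On the other hand,

$$
\lambda=\deg\big(c_1(g^*\mathcal O(1))^N\sigma^r\cap[\Sigma]\big)
$$

is the degree over $F$ of a zero-cycle on $\Sigma$. Since $\Sigma$ maps to the anisotropic quadric $Q$, this degree is even. ∎

## 5. Proof of Theorem A

Fix $0\le j\le m$ with $j<d$ and $m-j<i$. We must show that $\binom mj$ is even. By Proposition 4.2, it suffices to construct $w$ with

$$
\deg\rho(w)\equiv\binom mj\pmod2. \tag{5}
$$

Put $a=d-1-j$ and $b=i-1-(m-j)$. Both are nonnegative. Let $h$ be the hyperplane class of $\mathbb P(V)$. In this section, the twist $(1)$ refers to $\mathcal O_{\mathbb P(V)}(1)$.

After a purely transcendental extension, choose $\Omega,f,\mathcal E,\tau$ as in Proposition 3.1. Let $E\subset V_K$ be the fibre of $\mathcal E$ at $\eta$, and let $\mathcal N=(V\otimes\mathcal O_\Omega)/\mathcal E$, a bundle of rank $m$. Define

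$$
B=\{\tau=0\}\subset\mathbb P(\mathcal E),\qquad A=(\Omega\times\mathbb P(V))\setminus B.
$$

Then $A$ is open in $\mathbb P\times\mathbb P(V)$, and $B_\eta$ is an anisotropic quadric over $K$ (empty if $i=1$).

### Step 1. Construction of $w$

Let $T\subset H\times\mathbb P(V)$ consist of the triples $(\ell,\zeta,[v])$ with $\zeta\times\{[v]\}\subset A$. It is open because $\pi$ is finite, and it has dimension $2N+m+i-1$.

On the open subset of $H$ where $\zeta\subset\Omega$, put $\mathcal N^{[2]}=\pi_*x^*\mathcal N$. This is a bundle of rank $2m$ with fibre $\Gamma(\zeta,\mathcal N|_\zeta)$. Its formation commutes with base change. The quotient map $V\otimes\mathcal O_\Omega\to\mathcal N$ induces a section

$$
\nu\in\Gamma\big(T,\mathcal N^{[2]}(1)\big).
$$

Let $R$ be its zero scheme. A geometric point $(\ell,\zeta,[v])$ of $T$ lies in $R$ exactly when the constant vector $v$ is a section of $\mathcal E|_\zeta$.

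Suppose that such a point also has $[v]\in Q$. In the ring of functions on $\zeta$ we then have

$$
0=q(v)=f\,\tau(v).
$$

By the definition of $T$, the function $\tau(v)$ is a unit. Therefore $f|_\zeta=0$, which means $\zeta\subset P$. We have proved the inclusion of sets

$$
R\cap(H\times Q)\subset(H_P\times Q)\cap T. \tag{6}
$$

By (6), we may regard

$$
w^\circ=\sigma^ah^b\cap\big(Q\cdot\mathbf Z(\nu)\big)
$$

as a class on $(H_P\times Q)\cap T$. Its dimension is

$$
(2N+m+i-1)-2m-1-(a+b)=2N-d=N+r-1.
$$

Taking the closure of a representing cycle, choose $w\in\mathrm{CH}_{N+r-1}(H_P\times Q)$ restricting to $w^\circ$.

### Step 2. Restriction to the diagonal

Identify $\Delta$ with $I$, and put

$$
T'=(\Delta\times\mathbb P(V))\cap\pi^{-1}(T)=\{(x,\ell,[v]):(x,[v])\in A\}.
$$

Let $\delta:T'\to T$ be the restriction of $\pi$. It sends $(x,\ell,[v])$ to $(\ell,2x,[v])$. By the compatibilities recalled in Section 2, the restriction of $\Delta\cdot\pi^*w$ to the part lying in $T'$ is the image of

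$$
\sigma^ah^b\cap\big(Q\cdot\mathbf Z(\delta^*\nu)\big). \tag{7}
$$

Let $\omega=L_1^{\otimes2}\otimes\det S^\vee$ be the relative cotangent bundle of $I\to G$. Restriction from the divisor $2x$ to $x$ gives an exact sequence on $T'$:

$$
0\to x^*\mathcal N\otimes\omega(1)\to\delta^*\mathcal N^{[2]}(1)\to x^*\mathcal N(1)\to0.
$$

The image of $\delta^*\nu$ in the last bundle has zero scheme

$$
M=\{(x,\ell,[v]):(x,[v])\in\mathbb P(\mathcal E)\setminus B\}.
$$

This is smooth of codimension $m$ in the smooth variety $T'$. On $M$, the section $\delta^*\nu$ is a section $\nu'$ of the first bundle.

We have $\mathbf Z(\delta^*\nu)=\mathbf Z(\nu')$. To see this, factor the zero section of the middle bundle through the first bundle, and use functoriality of refined Gysin maps [Fu, Theorem 6.5]. The inclusion of the subbundle pulls $[T']$ back to $[M]$, since $M$ is regularly embedded of the expected codimension. The zero section of the subbundle then gives $\mathbf Z(\nu')$.

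It follows that the image of $\mathbf Z(\delta^*\nu)$ in $\mathrm{CH}(M)$ is $c_m(x^*\mathcal N\otimes\omega(1))\cap[M]$.

On $M$ we have $q=f\tau$, and $\tau$ vanishes nowhere. So the pullback of $Q$ to $M$ equals the effective Cartier divisor $M_P=M\times_{\mathbb P}P$. The image of (7) in $\mathrm{CH}(M_P)$ is therefore

$$
\sigma^ah^b\,c_m\big(x^*\mathcal N\otimes\omega(1)\big)\cap[M_P]. \tag{8}
$$

### Step 3. The degree

The fibre of $T'$ over $\eta$ is

$$
\Theta=\Pi\times_K\big(\mathbb P(V_K)\setminus B_\eta\big).
$$

Its complement in $\Pi\times_K\mathbb P(V_K)$ maps to the anisotropic quadric $B_\eta$, so all closed points of that complement have even degree. By the localization sequence, degree modulo $2$ is a well-defined homomorphism

$$
\mathrm{CH}_0(\Theta)\to\mathbb Z/2.
$$

Thus the parity of $\deg\rho(w)$ can be computed from the image of $\rho(w)$ in $\mathrm{CH}_0(\Theta)$.

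The generic fibre of $M_P$ is $\Pi\times_K(\mathbb P(E)\setminus B_\eta)$. On it, $x^*\mathcal N$ and $L_1$ are trivial, so $c_1(\omega)=\sigma$. By (8), the image of $\rho(w)$ in $\mathrm{CH}_0(\Theta)$ is the restriction of

$$
\sigma^{r-1+a}h^b(\sigma+h)^m\cap[\Pi\times_K\mathbb P(E)].
$$

Here $\Pi\times_K\mathbb P(E)\cong\mathbb P_K^{N-1}\times\mathbb P_K^{i-1}$, with hyperplane classes $\sigma$ and $h$. Since

$$
r-1+a=N-1-j,\qquad b=i-1-(m-j),
$$

this class has degree $\binom mj$. This proves (5), and hence Theorem A. ∎

## 6. Numerical consequences

The function $\circ$ is symmetric and nondecreasing in each variable, and $a\circ1=a$. In particular, $a\circ b\ge\max(a,b)$. The following properties are well known (see [Pf, Pl]); we include the proofs.

**Lemma 6.1.**

1. *$2^t\circ b=2^t\lceil b/2^t\rceil$. In particular, $a\circ b\le2^t$ if $a,b\le2^t$.*
2. *If $2^t<a,b\le2^{t+1}$, then $a\circ b=2^{t+1}$.*
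3. *If $a\le2^t<b$, then $a\circ b=2^t+\big(a\circ(b-2^t)\big)$.*
4. *For all $a,b$, there is $e\ge0$ with $a\circ b=(\lceil a/2^e\rceil+\lceil b/2^e\rceil-1)2^e$.*

*Proof.* (1) Put $c=\lceil b/2^t\rceil$ and work modulo $(X^{2^t},Y^b)$. Then $(X+Y)^{c2^t}=Y^{c2^t}=0$. On the other hand,

$$
(X+Y)^{c2^t-1}=Y^{(c-1)2^t}(X+Y)^{2^t-1}
$$

contains the nonzero monomial $X^{2^t-1}Y^{(c-1)2^t}$.

(2) The upper bound follows from (1). For the lower bound, $(X+Y)^{2^{t+1}-1}$ contains $X^{2^t}Y^{2^t-1}$.

(3) We have $a\circ b>2^t$. For $n\ge2^t$, we have $(X+Y)^n\equiv Y^{2^t}(X+Y)^{n-2^t}\pmod{X^a}$. The formula follows.

(4) Use induction on $\max(a,b)$, taking $e=0$ when $a=b=1$. Suppose that $a\le b$ and $2^t<b\le2^{t+1}$. If $a>2^t$, take $e=t+1$. Otherwise, take the exponent $e$ for $(a,b-2^t)$. It satisfies $2^e\le a\circ(b-2^t)\le2^t$, so it also works for $(a,b)$ by (3). ∎

**Deduction of (a), (b) and (c).** Statement (a) follows from $d\le d\circ i$.

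For (b), Theorem A with $q=p$ gives $(X+Y)^d\in(X^d,Y^r)$. Since $d/2^u$ is odd, $(X+Y)^d$ contains $X^{d-2^u}Y^{2^u}$. Hence $r\le2^u$.

For (c), note that

$$
(X+Y)^{d+2^u-1}=(X^{2^u}+Y^{2^u})^{d/2^u}(X+Y)^{2^u-1}
$$

contains $X^{d-1}Y^{2^u}$. Hence $d\circ i\ge d+2^u$ when $i>2^u$. ∎

For the corollaries, we use the following consequence of $\dim q=m+i$ and $k=m-i$:

$$
i\le n\le m\quad\Longrightarrow\quad|\dim q-2n|\le k. \tag{9}
$$

**Proof of Corollary C.** If $i=0$, take $a=0$ and $\epsilon=k$. Assume $i\ge1$.

We have $d\ge2^s$. Otherwise $2^u\le d<2^s$, and (b) would give $\dim p\le d+2^u\le2^s$.

Put $a=\lceil i/2^s\rceil$. By Lemma 6.1(1) and Theorem A,

$$
i\le a2^s=2^s\circ i\le d\circ i\le m.
$$

Now apply (9). ∎

**Proof of Corollary D.** If $[i,m]$ contains a multiple of $2^{s+1}$, then (9) gives the first alternative. Otherwise,

$$
a2^{s+1}<i\le m<(a+1)2^{s+1}
$$

for some $a\ge0$. By Lemma 6.1(4) and Theorem A, there is $t\ge 0$ such that, with $c=\lceil i/2^t\rceil$,

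$$
i\le c2^t\le(c+y_t)2^t\le m.
$$

This forces $t\le s$. The case $t=s$ is impossible, because $y_s=1$ and one of $c,c+1$ is even.

Put $x=c-a2^{s+1-t}$ and $\epsilon=\dim q-a2^{s+2}>0$. The displayed inequalities give $0<x<2^{s+1-t}-y_t$ and $k\ge y_t2^t$. The bounds on $\epsilon$ follow from $\dim q=2i+k=2m-k$. ∎

## 7. Sharpness

The conditions of Theorem B are necessary, by Theorem A applied to $(p,p)$ and to $(p,q)$. We now prove that they are sufficient. They imply that $d,r,i\le m$.

Choose $e$ with $2^e\ge m$, and let $L=F_0(z_0,\dots,z_{e-1})$ be a rational function field. Define diagonal forms $\varphi_n$ of dimension $n\le2^e$ by

$$
\varphi_1=\langle1\rangle,\qquad\varphi_{2^t+n}=\varphi_{2^t}\perp z_t\varphi_n\quad(1\le n\le2^t).
$$

If $\varphi,\psi$ are anisotropic over a field and $z$ is an indeterminate, then $\varphi\perp z\psi$ is anisotropic, by comparing the parities of degrees in $z$. Hence every $\varphi_n$ is anisotropic.

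The form $\varphi_{2^t}$ is the diagonal of a bilinear Pfister form. Over any extension of $L$, each of its nonzero values is therefore a similarity factor [EKM, Corollary 6.2].

**Lemma 7.1.** *Let $1\le a,b\le2^e$, and let $c$ be a value of $\varphi_a$ over an extension $L'$ of $L$. There is a linear map $\theta:(L')^b\to(L')^{a\circ b}$ such that*

$$
\varphi_{a\circ b}(\theta v)=c\,\varphi_b(v)\quad\text{for all }v.
$$

*Proof.* If $a=b$ is a power of $2$, use a similarity, or the zero map when $c=0$. In general, use induction on $\max(a,b)$. Suppose that $2^t<\max(a,b)\le2^{t+1}$. Lemma 6.1 gives three cases.

* If $a,b>2^t$, then $a\circ b=2^{t+1}$. Restrict the map for $\varphi_{2^{t+1}}$ to the first $b$ coordinates.
* If $a\le2^t<b$, then $\varphi_{a\circ b}=\varphi_{2^t}\perp z_t\varphi_{a\circ(b-2^t)}$. Take the direct sum of the maps for $(2^t,2^t)$ and $(a,b-2^t)$.
* If $b\le2^t<a$, then $\varphi_{a\circ b}=\varphi_{2^t}\perp z_t\varphi_{(a-2^t)\circ b}$. Write $c=c_1+z_tc_2$, where $c_1$ is a value of $\varphi_{2^t}$ and $c_2$ is a value of $\varphi_{a-2^t}$. Let $\theta_1,\theta_2$ be the corresponding maps for $(2^t,b)$ and $(a-2^t,b)$. Take $\theta v=(\theta_1v,\theta_2v)$. ∎

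Over $F=L(z)$, consider the anisotropic forms

$$
p=\varphi_d\perp(-z)\varphi_r,\qquad q=\varphi_m\perp(-z)\varphi_i.
$$

Write $x=(x_1,\dots,x_d)$ and $y=(1,y_2,\dots,y_r)$. Solving $p(x,y)=0$ for $z$ gives

$$
F(p)=L(x_1,\dots,x_d,y_2,\dots,y_r),\qquad z=\varphi_d(x)/\varphi_r(y).
$$

This field is purely transcendental over $L$, so $\varphi_d$ and $\varphi_m$ stay anisotropic over it. Their codimensions in $p$ and $q$ give

$$
\mathfrak i_0(p_{F(p)})\le r,\qquad\mathfrak i_0(q_{F(p)})\le i.
$$

By Lemma 7.1, the element $z=\varphi_d(x)\,\varphi_r\big(y/\varphi_r(y)\big)$ is a value of $\varphi_{d\circ r}=\varphi_d$ over $F(p)$. Apply the lemma again, with $a=d$, $c=z$, and $b=r$ or $b=i$. Since $d\circ r=d$ and $d\circ i\le m$, we obtain linear maps $\theta,\theta'$ over $F(p)$ with

$$
\varphi_d(\theta v)=z\varphi_r(v),\qquad\varphi_m(\theta'v')=z\varphi_i(v').
$$

Their graphs are totally isotropic subspaces of $p_{F(p)}$ and $q_{F(p)}$, of dimensions $r$ and $i$. Both upper bounds are therefore attained, and $(p,q)$ realizes $(d,r,m,i)$. This proves Theorem B. ∎

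In characteristic $2$, these examples are quasilinear. Theorem B does not assert that every quadruple occurs when the dimensions of the radicals are also prescribed.
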